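\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Av}{Av}

\title[A nonlinear fractional heat equation from a chain of oscillators]{A nonlinear fractional heat equation as the hydrodynamic limit of a chain of oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a harmonic chain with a local noise that conserves momentum and energy, in which neighboring particles exchange their momenta at a rate that depends on these momenta. In the superdiffusive time scale $n^{3/2}$ the empirical energy converges to the solution of a quasilinear fractional heat equation. The fractional Laplacian in this equation is taken with respect to a distance determined by the solution itself. The result holds for all times, with no smallness assumption on the nonlinearity or on the temperature profile. We also prove global existence and uniqueness for the limit equation.
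\end{abstract}

\maketitle

\section{Introduction}

One-dimensional systems that conserve momentum are not expected to obey Fourier's law. Long sound waves carry energy over large distances before they are damped, and the heat equation should be replaced by a fractional one \cite{vB,Sp}. Jara \cite{J} derived nonlinear fractional heat equations $\partial_t u=\mc L\phi(u)$, with $\mc L$ the generator of a stable process, from particle systems with long jumps. He predicted that fractional heat equations would also be the hydrodynamic limits of one-dimensional heat conduction models with conservative noise. In those models all interactions are local, so the long jumps have to be produced by the dynamics.

The linear case is now well understood. For the harmonic chain with the noise of Basile, Bernardin and Olla \cite{BBO}, the equation $\partial_tT=-c(-\Delta)^{3/4}T$ was obtained through a kinetic limit in \cite{BOS,JKO1} and directly in \cite{JKO2}. Related results are in \cite{LMP,BGJ,KO1}, and heat baths are treated in \cite{KO2}. These works use the fact that second moments satisfy closed linear equations. For nonlinear dynamics, the available scaling limits beyond the Euler scale concern fluctuations in equilibrium, with a nonlinearity that vanishes in the limit \cite{BGJS,GH,HO}. To our knowledge, no nonlinear fractional heat equation has been derived from a dynamics with local interactions.

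We give such a derivation here. To the model of \cite{BBO} we add exchanges of neighboring momenta, at a rate that depends on the two momenta. The moment equations no longer close, and the viscosity becomes a function $\gamma(T)$ of the temperature. We prove that the hydrodynamic equation is
\begin{equation}\label{hydro}
\partial_tT(u)=\frac{3}{16\sqrt\pi}\ \mathrm{p.v.}\!\int_{\bb R}
\frac{\gamma(T(u))\,\gamma(T(v))}{\big|\int_u^v\gamma(T(w))\,dw\big|^{5/2}}\,\big(T(v)-T(u)\big)\,dv .
\end{equation}
This confirms the prediction of \cite{J} in a nonlinear model, with one correction: the equation does not have the form $\partial_tu=\mc L\phi(u)$. A sound wave can be absorbed on its way from $u$ to $v$, so the exchange of energy between these points depends on the temperature in between. The integral in the denominator plays the role of the optical depth in radiative transfer. The springs in our model are harmonic, and the collision rates satisfy a gradient condition for the momentum. We do not treat anharmonic springs.

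The proof starts from the entropy method of \cite{GPV}, which meets three obstacles. First, the energy current is carried by thermal fluctuations of wavelength $\sqrt n$, and these are not in local equilibrium. Even the law of large numbers therefore needs a Boltzmann--Gibbs principle \cite{BR} far from equilibrium. We obtain one by combining a moving particle lemma with Stein's method \cite{St}, and we control the fluctuations with an $H^{-1}$ identity in the spirit of Chang and Yau \cite{CY}. Second, the Dirichlet form gives a two-blocks estimate only up to distance $n^{3/4}$. Third, entropy does not prevent the energy from concentrating. We overcome the last two obstacles by using that sound moves while heat, in the Euler scale, does not. This is a form of compensated compactness \cite{Ta}, a method used for hyperbolic limits of lattice gases by Fritz and T\'oth \cite{FT}.

Section \ref{s2} contains the model and the results. In Section \ref{s3} we prove the hydrodynamic limit, postponing the main estimates. Section \ref{s4} is devoted to the moving particle lemma, Section \ref{s5} to the replacement lemma and Section \ref{s6} to the Boltzmann--Gibbs principle. In Section \ref{s7} we prove the energy estimate, adapting the variational argument of \cite{J}. Existence and uniqueness for \eqref{hydro} are proved in Section \ref{s8}, which can be read on its own.

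\section{The model}\label{s2}

Let $\bb T_n=\bb Z/n\bb Z$ and $\bb T=\bb R/\bb Z$. A configuration is $\eta=(r_x,p_x)_{x\in\bb T_n}\in\bb R^{2n}$, where $p_x$ is the momentum of particle $x$ and $r_x$ is the stretch of the spring between $x$ and $x+1$. We write $\nabla a_x=a_{x+1}-a_x$ and $\Delta a_x=\nabla a_x-\nabla a_{x-1}$. We denote by $F^x$ the function $F$ evaluated after exchanging $p_x$ and $p_{x+1}$. The generator is $L=A+S$, where
\[
A=\sum_x\big(\nabla p_x\,\partial_{r_x}+\nabla r_{x-1}\,\partial_{p_x}\big),\qquad
SF=\frac{\gamma_0}6\sum_xY_x^2F+\sum_xc(p_x,p_{x+1})(F^x-F),
\]
$\gamma_0>0$, and
\[
Y_x=(p_{x+1}-p_{x-1})\partial_{p_x}+(p_{x-1}-p_x)\partial_{p_{x+1}}+(p_x-p_{x+1})\partial_{p_{x-1}} .
\]
The field $Y_x$ rotates three momenta, keeping their sum and their kinetic energy fixed. The collision rate satisfies:
\begin{itemize}
\item[{\bf (G)}] $c(p,p')=(\phi(p)-\phi(p'))/(p-p')$, where $\phi$ is smooth and odd, $\phi'>0$, and $\psi(p)=\phi(p)-\gamma_1p$ has compact support for some $\gamma_1>0$.
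\end{itemize}
Thus $c$ is smooth, symmetric and bounded between two positive constants.

\subsection{Conservation laws and invariant measures}
Put $\gamma_\infty=\gamma_0+\gamma_1$, $\psi_x=\psi(p_x)$ and
\begin{gather*}
e_x=\tfrac12p_x^2+\tfrac14(r_{x-1}^2+r_x^2),\qquad j_x=-\tfrac12(p_x+p_{x+1})r_x,\qquad b_x=\tfrac12(\psi_xp_{x+1}-\psi_{x+1}p_x),\\
\Phi_x=\gamma_\infty p_x+\tfrac{\gamma_0}6\Delta p_x+\psi_x,\qquad s_x=c(p_x,p_{x+1})(\nabla p_x)^2+\tfrac{\gamma_0}3(\Delta p_x)^2 .
\end{gather*}
Then $Lr_x=\nabla p_x$ and $Lp_x=\nabla r_{x-1}+\Delta\Phi_x$. For any weights $w_x$,
\begin{equation}\label{en}
L\sum_xw_xe_x=\sum_x\nabla w_x\,(j_x+b_x)+O\Big(\sum_{|x-z|\le2}|\Delta w_x|\,p_z^2\Big).
\end{equation}
Indeed, $c(p_x,p_{x+1})\nabla(p^2)_x=\nabla(p\phi(p))_x-2b_x$, and
\[
Y_x^2(p_{x+1}^2-p_{x-1}^2)=6(p_{x-1}^2-p_{x+1}^2)+6(p_xp_{x+1}-p_{x-1}p_x)
\]
is a gradient.

Let $\nu_T$ be the measure under which all the $r_x,p_x$ are independent centered Gaussians of variance $T$. With respect to $\nu_T$, $A$ is antisymmetric and $S$ is symmetric. The \emph{viscosity} is
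\[
\gamma(T)=\gamma_0+\int\phi'(p_0)\,d\nu_T=\gamma_\infty+\frac1T\int p_0\psi(p_0)\,d\nu_T .
\]
It is Lipschitz and bounded between two positive constants, and $|\gamma(T)-\gamma_\infty|\le C/T$. Also $\int s_x\,d\nu_T=2\gamma(T)T$. We set $\gamma(T)=\gamma(|T|)$ for $T<0$.

\subsection{The hydrodynamic equation}
Functions on $\bb T$ are identified with periodic functions on $\bb R$. Let $h_T(u,v)$ be the kernel in \eqref{hydro}, including the constant, and define
\[
\mc E_T(f,g)=\frac12\int_{\bb T}\int_{\bb R}h_T(u,v)\big(f(v)-f(u)\big)\big(g(v)-g(u)\big)\,dv\,du .
\]
The kernel is comparable to $|u-v|^{-5/2}$, uniformly in $T$. In the coordinate $\tau(u)=\int_0^u\gamma(T)$ we have $\mc E_T(f,g)=2^{-3/2}\int f\,(-\partial_\tau^2)^{3/4}g\,d\tau$, the integral being over one period. We write $\mc E_\infty$ for the form obtained when $\gamma(T)$ is replaced by $\gamma_\infty$.

Fix $t_0>0$. An \emph{energy solution} of \eqref{hydro} with initial profile $T_0$ is a function $T\in L^2([0,t_0],H^{3/4}(\bb T))$ such that
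\[
\int T_t\,\varphi\,du=\int T_0\,\varphi\,du-\int_0^t\mc E_{T_s}(T_s,\varphi)\,ds
\]
for every smooth $\varphi$ and almost every $t$.

\begin{theorem}\label{t1}
For every positive $T_0\in H^1(\bb T)$ and every $t_0$, equation \eqref{hydro} has exactly one energy solution. It is continuous, it is bounded in $H^1(\bb T)$, and $\min T_0\le T\le\max T_0$.
\end{theorem}

\subsection{The hydrodynamic limit}
Let $\hat a(k)=n^{-1/2}\sum_xa_xe^{-ikx}$ for $k\in\frac{2\pi}n\bb Z$. Sums over $k$ run over $(-\pi,\pi]$. Probability measures $\mu^n$ are \emph{associated} to $T_0$ if $\pi^n(\varphi)=n^{-1}\sum_x\varphi(x/n)e_x$ converges to $\int\varphi T_0$ in $\mu^n$-probability for every continuous $\varphi$.

\begin{theorem}\label{t2}
Assume {\bf (G)}. Let $\mu^n$ be associated to a positive $T_0\in H^1(\bb T)$, and suppose that for some constant $C$ and all $n$,
\begin{itemize}
\item[{\bf (H)}] the relative entropy satisfies $H(\mu^n|\nu_1)\le Cn$;
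\item[{\bf (S)}] $\int(|\hat r(k)|^2+|\hat p(k)|^2)\,d\mu^n\le C$ for every $k$.
\end{itemize}
Let $\eta_t$ be the process with generator $n^{3/2}L$ and initial law $\mu^n$. Then for every $t\ge0$ the laws of $\eta_t$ are associated to $T_t$, where $T$ is the energy solution of \eqref{hydro}.
\end{theorem}

The hypotheses hold for the local Gibbs measures, under which the $r_x,p_x$ are independent centered Gaussians of variance $T_0(x/n)$. Condition {\bf (S)} says that the initial energy is thermal. Macroscopic mechanical energy moves on a shorter time scale \cite{KO1}.

\begin{remark}
By injectivity of the Laplace transform, $\gamma$ is constant only when $\psi=0$. Otherwise $\gamma$ is strictly monotone on some interval. Add to a constant profile two positive bumps with disjoint supports, keeping the values in this interval. Each bump changes the optical distance to the other one. Hence, outside their supports, the right side of \eqref{hydro} is not additive in the bumps. Any expression of the form $\mc L\phi(T)$ is additive.
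\end{remark}

\subsection{Entropy estimates}
Throughout, $\ell=\sqrt n$, so the generator of $\eta_t$ is $\ell^3L$. We omit integer parts. For large $\kappa$ the conserved event $\{\sum_xe_x\le\kappa n\}$ has probability tending to one. Conditioning on it preserves the hypotheses, so we assume that it holds surely. In particular $|p_x|,|r_x|\le C\ell$. Let $\mu$ be $\nu_1$ conditioned on this event.

An \emph{observable} is a family of functions $X_y(t,\eta)$ indexed by $y\in\bb R/n\bb Z$. Families indexed by sites are regarded as step functions of $y$. We write $\Av X$ for the average over $y$, and
\[
\mc I(X)=\frac1{t_0}\int_0^{t_0}\Av X(t,\eta_t)\,dt,\qquad \<X\>=\bb E\,\mc I(X),\qquad\|X\|_q=\<|X|^q\>^{1/q}.
\]
Uniform integrability of observables, as $n\to\infty$, and error terms ``in $L^q$'' refer to the expectation $\<\cdot\>$. We write $X\simeq0$ if $\mc I(\varphi(t,y/n)X)\to0$ in probability for every $\varphi\in C_c^\infty((0,t_0)\times\bb T)$. By Dynkin's formula, $\<LZ\>=O(\ell^{-3})$ for smooth, uniformly bounded $Z_y(\eta)$.

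Let $\mc D(F)=\sum_x\int[(F^x-F)^2+(Y_xF)^2]\,d\mu$. Choose $c_0>0$ such that $-\int FLF\,d\mu\ge c_0\mc D(F)$.

\begin{lemma}\label{FK}
Let $X^1,\dots,X^N$ be bounded observables such that $\int\Av X^i\,F^2d\mu\le c_0\ell\,\mc D(F)$ for all $i,t$ and all smooth $F$. Then $\bb E\max_i\mc I(X^i)\le C(1+n^{-1}\log N)$.
\end{lemma}

\begin{proof}
By the Feynman--Kac bound \cite[Appendix 1]{KL}, $\exp\{nt_0\mc I(X^i)\}$ has mean at most $1$ for the process started from $\mu$. Now use the entropy inequality and {\bf (H)}.
\end{proof}

We call $X$ \emph{odd} if $(X_x)^x=-X_x$ for every site $x$. In that case $|\int X_xF^2d\mu|^2\le\int(F^x-F)^2d\mu\int X_x^2F^2d\mu$. Hence for odd $X^1,\dots,X^N$,
\begin{equation}\label{odd1}
\bb E\max_i\mc I\big(X^i-C\ell^{-3}(X^i)^2\big)\le C(1+n^{-1}\log N).
\end{equation}
Applying this to $\pm\lambda X$ and optimizing over $\lambda$, we get
\begin{equation}\label{odd}
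\bb E|\mc I(X)|\le C\ell^{-3/2}\|X\|_2\qquad\text{for odd }X.
\end{equation}
In the same way, $\bb E|\mc I(Y_xZ_x)|\le C\ell^{-3/2}\|Z\|_2$ for smooth $Z$.

\section{The chain with nonlinear collisions}\label{s3}

Here we prove Theorem \ref{t2}, assuming the estimates of the later sections.

\subsection{The sound fields}
For an integer $m$, let $\bar a_x=\bar a^m_x$ be the mean of a sequence $a$ over the block $\Lambda_x=\{x,\dots,x+m-1\}$. The next bound is proved in Section \ref{s4}.

\begin{proposition}\label{var}
For $1\le m\le\ell$ we have $\|\bar p\|_2+\|\bar r\|_2+\|\bar\psi\|_2\le Cm^{-1/2}$.
\end{proposition}

It follows that $n^{-1}\sum_{|k|\le1/m}\<|\hat a(k)|^2\>\le C/m$ for $a=p,r,\Phi$. By a dyadic decomposition,
\begin{equation}\label{spec}
n^{-1}\sum_k\min(m^2,k^{-2})\<|\hat a(k)|^2\>\le Cm .
\end{equation}
For $f$ piecewise smooth with compact support, put
\begin{gather*}
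P_y(f)=\ell^{-1/2}\sum_xf\big(\tfrac{x-y}\ell\big)p_x,\qquad R_y(f)=\ell^{-1/2}\sum_xf\big(\tfrac{x+1/2-y}\ell\big)r_x,\\
U^\pm(f)=\frac{R(f)\mp P(f)}{\sqrt2},\qquad a[f]_y=\ell^{-1}\sum_xf\big(\tfrac{x-y}\ell\big)a_x .
\end{gather*}
The field $\Phi(f)$ is defined like $P(f)$. If $f$ is supported in an interval of length $\lambda\in[\ell^{-1},1]$, summation by parts gives
\begin{equation}\label{field}
\|P(f)\|_2+\|R(f)\|_2+\|\Phi(f)\|_2\le C\sqrt\lambda\,\mathrm{TV}(f),
\end{equation}
where $\mathrm{TV}$ is the total variation. In particular, for fixed $f$ all these fields are bounded in $L^2$.

From now on test functions are smooth unless we say otherwise. An exchange at $x$ changes $U^\pm(f)$ by $O(\ell^{-3/2}|\nabla p_x|)$, which is $O(\ell^{-1/2})$. Taylor's formula gives
\begin{align}
\partial_yU^\pm(f)&=-\ell^{-1}U^\pm(f'),\qquad (A\pm\partial_y)U^\pm(f)=o(n^{-1})\ \text{ in }L^2,\label{AU}\\
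nSF(U^\pm(f))&=\mp2^{-1/2}\Phi(f'')\,F'+\tfrac14s[(f')^2]\,F''+o(1)\ \text{ in }L^1,\label{SU}
\end{align}
for $F$ with bounded second and third derivatives.

Finally, fix a smooth, even probability density $\rho$, supported in $[-2,2]$ and equal to a positive constant on $[-1,1]$. Put $\rho_\lambda=\lambda^{-1}\rho(\cdot/\lambda)$ and $a^\lambda_y=\sum_x\rho_\lambda(x-y)a_x$. The \emph{local temperature} is $\vartheta=e^\ell$.

\subsection{The energy current}
Fix an even $f$ with $\int f=1$. Let $f^K=Kf(K\cdot)$ and
\[
J_K=-P(f^K)R(f^K)=\tfrac12\big(U^+(f^K)^2-U^-(f^K)^2\big).
\]
For functions on $\bb R$ we write $\hat f(k)=\int f(z)e^{-ikz}dz$.

\begin{lemma}\label{cur}
For every trigonometric polynomial $\varphi$ and every $K\ge1$,
\[
\limsup_n\sup_{t\le t_0}\bb E\Big|\pi^n_t(\varphi)-\pi^n_0(\varphi)-\int_0^t\Av\big(\varphi'(y/n)J_K\big)ds\Big|\le C(\varphi)K^{-1/2}.
\]
\end{lemma}

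\begin{proof}
We may assume that $h_x=\varphi'(x/n)=e^{iqx}$, with $nq$ fixed. By \eqref{en}, the drift of $\pi^n_t(\varphi)$ is $\ell\Av h(j+b)+O(1/\ell)$. Its martingale has variance at most $C\ell^3n^{-4}\sup\sum_xp_x^4\le C/\ell$. The observable $b$ is odd and bounded in $L^2$, so by \eqref{odd} it contributes $O(\ell^{-1/2})$.

It remains to treat $j=-r\,\mathsf Bp$, where $\mathsf Bp_x=(p_x+p_{x+1})/2$. Let $m=\ell/K$ and $\omega(k)=2|\sin(k/2)|$. Define the Fourier multipliers
\[
\mathsf R(k)=\chi(k)\hat f(mk)^2,\qquad\mathsf G(k)=-\frac{1-\mathsf R(k)}{\omega^2(\gamma_\infty-\gamma_0\omega^2/6)},
\]
where $\chi\in C_c^\infty(-\pi,\pi)$ is even and equals $1$ near $0$. We have $|\mathsf G|+|k\mathsf G'|\le C\min(m^2,k^{-2})$ and $|\mathsf G'|\le Cm^3$. The function $Q=\Av(hr\,\mathsf{BG}p)$ satisfies
\[
\Av hj=-\Av(hr\,\mathsf{BR}p)-LQ+AQ-\Av(V\nabla\psi),\qquad V=\nabla\mathsf{GB}^*(hr).
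\]
We multiply this identity by $\ell$, integrate in time and estimate the last three terms.

The observable $V$ depends only on $r$, and $\|V\|_2^2\le Cm$ by \eqref{spec}. By \eqref{odd}, the last term contributes $O(K^{-1/2})$.

Next, $AQ=\Av h(\nabla p\,\mathsf{BG}p-r\,\mathsf{BG}\nabla^*r)$ is the sum of a quadratic form in $p$ and one in $r$. Both couple the modes $k$ and $-k-q$. After symmetrization their symbols vanish at $q=0$, so they are $O(|q|\min(m^2,k^{-2}))$. By \eqref{spec}, $AQ$ contributes $O(\ell m/n)=O(K^{-1})$.

For $\ell LQ$ we apply Dynkin's formula to $Q/n$. The boundary terms are $O(m^2/n)=O(K^{-2})$. Since $p_x^2\le Cn$, the martingale has variance at most $C\ell^3n^{-2}\|V\|_2^2\le C/K$.

Finally, by Poisson summation, $\ell\Av(hr\,\mathsf{BR}p)+\Av(\varphi'J_K)$ is a quadratic form with symbol $O_K((1+m|k|)^{-2})$. By \eqref{spec} it vanishes in $L^1$.
\end{proof}

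\subsection{Tightness and identification of limit points}
The following two theorems are proved in Sections \ref{s5} and \ref{s6}.

\begin{theorem}[Replacement lemma]\label{rep}\
\begin{itemize}
\item[i)] The observable $e$ is uniformly integrable.
\item[ii)] Let $g_x$ be $e_x$, $j_x$, or a continuous function of $(p_{x-1},p_x,p_{x+1})$ of at most quadratic growth. Let $\tilde g(T)=\int g_0\,d\nu_T$. Then $\|g[f]-\tilde g(\vartheta)\int f\|_1\to0$ for every piecewise smooth $f$.
\item[iii)] $\lim_{\epsilon\to0}\limsup_n\|\vartheta-e^{\epsilon n}\|_1=0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Boltzmann--Gibbs principle]\label{BG}
Let $f,g\in C_c^\infty(\bb R)$.
\begin{itemize}
\item[i)] $U^\pm(f)^2$ is uniformly integrable, and $\limsup_n\|U^\pm(\lambda^{-1}f(\cdot/\lambda))\|_2\to0$ as $\lambda\to\infty$.
\item[ii)] $\big(\Phi(g)-\gamma(\vartheta)P(g)\big)U^\pm(f)\simeq0$.
\end{itemize}
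\end{theorem}

By Lemma \ref{cur}, $t\mapsto\pi^n_t(\varphi)$ is close in $L^1$ to functions whose expected total variation is bounded in $n$. Together with Theorem \ref{rep} iii), this shows that $\vartheta$, as a random function of $t$ and $u=y/n$, is tight in $L^1([0,t_0]\times\bb T)$. Take a subsequence along which it converges in law to some $T$, jointly with the random measures $U^\pm(f)U^\pm(g)\,dt\,du$ for a countable dense set of $f,g$. Energy is conserved, so $\int T_t=\int T_0$ for almost every $t$.

The limits of these measures are nonnegative bilinear forms in $(f,g)$. They are continuous, because $U^\pm(f)$ is an integral of $-f'$ against the fields of indicator functions, and these obey \eqref{field}. They are invariant under a common translation of $f$ and $g$. By the Bochner--Schwartz theorem there are random nonnegative measures $N_\pm(dt,du,dk)$, even in $k$, such that
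\[
U^\pm(f)U^\pm(g)\,dt\,du\longrightarrow\frac1{2\pi}\int_k\hat f(k)\hat g(-k)\,N_\pm(dt,du,dk).
\]
By Theorem \ref{BG} i), they do not charge $\{k=0\}$ or any Lebesgue null set of points $(t,u)$. Moreover, by uniform integrability and the strong convergence of $\vartheta$, this convergence is preserved if we multiply by a bounded continuous function of $\vartheta$.

\begin{lemma}\label{kinl}
Almost surely, $N_\pm$ has a density, which is the periodic solution of
\begin{equation}\label{kin}
\pm\partial_uN_\pm=-\gamma(T)\,k^2\,(N_\pm-T).
\end{equation}
\end{lemma}

\begin{proof}
If $Z$ is a product of two sound fields, then $nLZ\simeq0$. To see this, apply Dynkin's formula to $\ell^{-1}\Av(\varphi Z)$. The term containing $\partial_t\varphi$ is $O(1/\ell)$. An exchange or a rotation changes $\ell^{-1}\Av(\varphi Z)$ by at most $Cn^{-1}\ell^{-3/2}(1+\max_y|U_y|)$ times the size of the momenta involved, where $U$ runs over the two fields. So the martingale has variance at most $Cn^{-1}\<1+\max_yU_y^2\>$. This is $O(1/\ell)$, since
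\[
\max_yU_y(f)^2\le\Av U(f)^2+2\ell\Av|U(f)U(f')|.
\]

Take first $Z=U^\pm(f)U^\mp(g)$. Then $\ell SZ\to0$ in $L^1$ and $\ell\partial_yZ\simeq0$, so \eqref{AU} gives $U^\pm(f)U^\mp(g')\simeq0$. Now take $Z=U^\pm(f)^2$ and recall that $\sqrt2P=U^--U^+$. By \eqref{AU}, \eqref{SU}, Theorem \ref{rep} ii) and Theorem \ref{BG} ii),
\[
\pm n\partial_yZ-\gamma(\vartheta)\big\{U^\pm(f)\big(U^\pm(f'')-U^\mp(f'')\big)+\vartheta\textstyle\int(f')^2\big\}\simeq0 .
\]
In the limit this is \eqref{kin}, tested against $\varphi(t,u)|\hat f(k)|^2$. The difference of two measure solutions, multiplied by $e^{\pm k^2\tau(u)}$, is invariant under translations of $u$. A periodic difference must therefore vanish on $\{k\ne0\}$.
\end{proof}

Explicitly, in the coordinate $\tau$,
\begin{equation}\label{Nexp}
N_\pm(\tau,k)=\int_0^\infty k^2e^{-k^2z}\,T(\tau\mp z)\,dz .
\end{equation}
Lemmas \ref{cur} and \ref{kinl} give, for trigonometric polynomials $\varphi$,
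\begin{equation}\label{lim}
\int(T_t-T_0)\varphi\,du=\lim_{K\to\infty}\frac1{4\pi}\sum_\pm\int_0^t\!\!\iint\hat f(k/K)^2\,\varphi\,\gamma(T)k^2(N_\pm-T)\,du\,dk\,ds
\end{equation}
in $L^1(dt\otimes\bb P)$. Formally this is \eqref{hydro}, because $\frac1{4\pi}\int k^4e^{-k^2z}dk=\frac3{16\sqrt\pi}z^{-5/2}$. Section \ref{s7} supplies the regularity that is needed.

\begin{theorem}[Energy estimate]\label{EE}
Almost surely, $T$ is an energy solution of \eqref{hydro}.
\end{theorem}

By Theorem \ref{t1}, $T$ and $N_\pm$ are therefore deterministic and independent of the subsequence. Fix $t\le t_0$. The integral in Lemma \ref{cur} converges in probability to the expression under the limit in \eqref{lim}. Since $T\in L^2H^{3/4}$, identity \eqref{sym} below shows that this expression tends to $-\int_0^t\mc E_{T_s}(T_s,\varphi)ds$ as $K\to\infty$. Thus $\pi^n_t(\varphi)\to\int T_t\varphi$ in probability, and Theorem \ref{t2} follows.

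\section{The moving particle lemma}\label{s4}

Let $\bar v_x$ be the empirical variance of the momenta in $\Lambda_x$, and let $\zeta$ be a standard Gaussian variable. For $g:\bb R\to\bb R$ bounded and continuous, put
\[
W_x^g=\frac1m\sum_{z\in\Lambda_x}g(p_z)-E\,g\big(\bar p_x+\sqrt{\bar v_x}\,\zeta\big),
\]
where $E$ averages over $\zeta$ only.

\begin{lemma}[Moving particle lemma]\label{mov}
Let $3\le m\le\ell$. Suppose that $G_x$ depends on the momenta in $\Lambda_x$ only through $\bar p_x$ and $\bar v_x$. Then
\[
\bb E|\mc I(W^gG)|\le C\sup|g|\,\big(m\ell^{-3/2}+m^{-1}\big)\|G\|_2 .
\]
\end{lemma}

\begin{proof}
Assume $|g|\le1$. Consider the uniform measure on the sphere of all $(p_1,\dots,p_m)$ with given mean and variance. Let $\mc D_m$ be the Dirichlet form of the exchanges and rotations inside the block. Call a function $X$ on the sphere \emph{negligible} if, with an absolute constant $C$,
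\[
\Big|\int XF^2\Big|\le C\big(\sqrt{m\mc D_m(F)}+m^{-1}\big)\qquad\text{whenever }\int F^2=1 .
\]
It is enough to show that $W^g$ is negligible. Indeed, we then condition $\mu$ on $\bar p_x$, $\bar v_x$ and all the other coordinates, and use that each bond belongs to at most $m$ blocks. We find that
\[
\pm\lambda W^gG-C\lambda m^{-1}|G|-C\lambda^2m^2\ell^{-3}G^2
\]
satisfies the hypothesis of Lemma \ref{FK}, and we optimize over $\lambda>0$.

Exchanges and rotations commute with affine changes of the momenta, so we may assume $\sum p_z=0$ and $\sum p_z^2=m$. A sum $\sum_zX_z$ is negligible if $(X_z)^z=-X_z$ and $\sum_zX_z^2\le Cm$. For example, $(p_i^2-1)/m=m^{-1}\sum_z\theta_z\nabla(p^2)_z$ with $|\theta_z|\le1$. So $p_i^2/m$ is negligible for each $i$.

Let $p^{(z)}$ be the list of momenta with $p_z$ deleted, and let
\[
H_{i,z}=w(p_z)\,V(p^{(z)}_i,p^{(z)}_{i+1}),\qquad1\le i\le m-2,\quad 1\le z\le m,
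\]
where $w$ grows at most linearly and $V$ at most quadratically. Then $(H_{i,z})^z=H_{i,z+1}$, and the average of $|H_{i,z}|$ over $i$ is at most $C(1+|p_z|)$. Telescoping in $z$, we conclude that for $d\in\{0,1,2\}$,
\begin{equation}\label{tel}
\frac1{m-2}\sum_i\Big(H_{i,i+d}-\frac1m\sum_zH_{i,z}\Big)\quad\text{is negligible.}
\end{equation}

Let $\chi$ be the bounded solution of Stein's equation $\chi'(p)-p\chi(p)=g(p)-Eg(\zeta)$. It satisfies $|\chi|+|\chi'|\le C$ \cite{St}. With $p=p_x$ and $p_\pm=p_{x\pm1}$,
\[
Y_x\big[\chi(p)(p_+-p_-)\big]=\chi'(p)(p_+^2+p_-^2)+p_+\big(\chi(p)-2p_-\chi'(p)\big)+p_-\chi(p)-2p\chi(p).
\]
Average this identity over $2\le x\le m-1$. The left side is negligible, by integration by parts. Apply \eqref{tel} with $w=\chi'$ to the first term on the right. It becomes $2m^{-1}\sum_z\chi'(p_z)$, up to an error
\[
O\big(m^{-1}(1+p_1^2+p_2^2+p_{m-1}^2+p_m^2)\big),
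\]
which is negligible. The last term is $-2m^{-1}\sum_zp_z\chi(p_z)$, up to an error of the same kind. To the second and third terms apply \eqref{tel} with $w(p)=p$. Here $V$ grows linearly, so $\sum_iV(p_i^{(z)},p_{i+1}^{(z)})$ is independent of $z$ up to $O(1+|p_{z-1}|+|p_z|+|p_{z+1}|)$. As $\sum p_z=0$, these two terms become $O(1/m)$. By Stein's equation, $2W^g$ is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{var}]
We may assume $m\ge3$. Since $\psi$ is odd,
\begin{equation}\label{Phibar}
\gamma_\infty\bar p+\bar\psi=\Gamma\,\bar p+W^\psi,\qquad\Gamma=\gamma_0+\int_0^1E\phi'\big(z\bar p+\sqrt{\bar v}\,\zeta\big)dz\ge\gamma_0 .
\end{equation}
Consider the squared $H^{-1}$ norm
\[
Q_m=\frac1{2n}\sum_{k\ne0}\omega(k)^{-2}\big(|\hat{\bar r}(k)|^2+|\hat{\bar p}(k)|^2\big).
\]
It satisfies $AQ_m=0$, and $\bb EQ_m(\eta_0)\le Cn$ by {\bf (S)}. An exchange at $x$ changes $p$ by the gradient of a sequence supported on one site, where it equals $\nabla p_x$. The vector $Y_xp$ is the gradient of a sequence supported on two adjacent sites, with sum $\pm\Delta p_x$. Therefore
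\[
LQ_m=-\Av(\bar p\,\bar\Phi)+\Av p\,\Av\Phi+\frac{\Av s}{2m}+O(m^{-2}).
\]
Note that $\Av(\bar p\Delta\bar p)=O(m^{-2})$. Using \eqref{Phibar} and Lemma \ref{mov} with $G=\bar p$,
\begin{equation}\label{H-1}
\begin{split}
\<\Gamma\bar p^2\>={}&\frac{\<s\>}{2m}+\frac{\bb E[Q_m(\eta_0)-Q_m(\eta_{t_0})]}{t_0\ell^3}+\<\Av p\,\Av\Phi\>\\
&+O(m^{-2})+O\big(m\ell^{-3/2}+m^{-1}\big)\|\bar p\|_2 .
\end{split}
\end{equation}
By {\bf (S)} and the conservation laws, $\|\Av p\|_2+\|\Av r\|_2\le C/\ell$. So \eqref{H-1} gives $\|\bar p\|_2^2\le C/m$, and also $\bb EQ_\ell(\eta_{t_0})\le Cn$. Since $Q_1\le CQ_\ell+C\ell^2$, we have $\bb EQ_1(\eta_{t_0})\le Cn$ as well.

For $\psi$, write $X_x=\bar\psi_{x+m}-\bar\psi_x=\sum_{z=0}^{2m-2}\theta_z\nabla\psi_{x+z}$ with $0\le\theta_z\le1$. Each product $X_x\nabla\psi_{x+z}$ changes sign under the exchange at $x+z$, up to an error $O(1/m)$ when $z=m-1$. By \eqref{odd}, $\|X\|_2^2\le C/m+Cm\ell^{-3/2}\|X\|_2$, so $\|X\|_2^2\le C/m$. Lemma \ref{mov} with $G_x=\bar\psi_{x+m}$ now gives
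\[
\|\bar\psi\|_2^2=\tfrac12\|X\|_2^2+\<\bar\psi_x\bar\psi_{x+m}\>\le Cm^{-1}+Cm^{-1/2}\|\bar\psi\|_2 .
\]

For $r$, let $q$ be the mean zero solution of $\nabla q=r-\Av r$, so that $\Av q^2\le2Q_1$. Let $\mathsf K$ be a real convolution operator, of operator norm $|\mathsf K|$. Dynkin's formula for $\Av(\mathsf Kq\,\mathsf Kp)$ gives the virial identity
\begin{equation}\label{vir}
\|\mathsf Kr\|_2^2=\|\mathsf Kp\|_2^2-\<\mathsf Kr\,\nabla\mathsf K\Phi\>+O(|\mathsf K|^2/n).
\end{equation}
We take $\mathsf Ka=\bar a$ and use $\|\nabla\bar\Phi\|_2\le C/m$.
\end{proof}

We will also need \eqref{H-1} with its sharp constant. For $m=\ell/K$ with $K\ge1$ fixed,
\begin{equation}\label{sharp}
\ell\<\Gamma\bar p^2\>\le\tfrac12K\<s\>+CK^{-1/2}+o(1).
\end{equation}
Indeed, $\|\Av\Phi\|_2\le C\ell^{-1/2}$, so we only have to check that $\bb E[Q_m(\eta_0)-Q_m(\eta_{t_0})]\le o(n)$. By {\bf (S)}, the modes $|k|>M/n$ contribute at most $Cn/M$. For $|k|\le M/n$, the function $E_k=\bb E(|\hat r(k)|^2+|\hat p(k)|^2)$ satisfies
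\[
E_k'\ge-2\ell^3k^2\sqrt{E_k}\,\big(\bb E|\hat\Phi(k)|^2\big)^{1/2},
\]
and $\<|\hat\Phi(k)|^2\>\le C\ell$. Thus $\sqrt{E_k}$ decreases by at most $CM^2\ell^{-1/2}$. Letting $n\to\infty$ and then $M\to\infty$ proves \eqref{sharp}.

\section{The replacement lemma}\label{s5}

We begin with two tools. The first expresses that sound travels through the energy profile. It says that the two cannot be correlated at short distances.

\begin{lemma}\label{inter}
Let $F$ be smooth and bounded, with bounded derivatives. Put $F^\pm=F(U^\pm(f))$ and $d=e\mp(j+b)$. For fixed $\lambda>0$ and $0<\epsilon\le1/4$,
\[
\big|\<(d^{\lambda\ell}-d^{\epsilon n})F^\pm\>\big|\le\<\mathfrak m\,|nSF^\pm|\>+o(1),\qquad\mathfrak m_y=\frac1n\sum_{|x-y|\le2\epsilon n}e_x .
\]
\end{lemma}

\begin{proof}
Let $w$ be the compactly supported primitive of $\rho_{\lambda\ell}-\rho_{\epsilon n}$, and put $Z_y=n^{-1}\sum_xw(x-y)e_x$. Then $|Z|\le\mathfrak m\le\kappa$, so $\<n(L\pm\partial_y)(ZF^\pm)\>\to0$. By \eqref{en} and \eqref{AU}, with errors in $L^1$,
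\[
n(L\pm\partial_y)Z=\mp(d^{\lambda\ell}-d^{\epsilon n})+o(1),\qquad n(L\pm\partial_y)F^\pm=nSF^\pm+o(1).
\]
An exchange or a rotation changes $F^\pm$ by $O(\ell^{-1/2})$. The sum of the absolute changes of $nZ$ is bounded in $L^1$. So the covariation term vanishes.
\end{proof}

The second tool is an integration by parts. Let $G\in C_c^\infty(-1,1)$ and $\Theta_y=\Theta(U_y^\pm(f),\vartheta_y,e_y^{\epsilon n})$. We assume that $\Theta_y$ is bounded in $L^2$ and that the derivatives $\Theta',\Theta''$ in the first variable are bounded. The last two arguments are not changed by exchanges inside $(y-\ell,y+\ell)$. The observable
\[
X_x=\ell^{1/2}\,\nabla p_x\int G\big(\tfrac{x-y}\ell\big)\frac{\Theta_y+(\Theta_y)^x}2\,dy
\]
is odd. Summation by parts, Taylor's formula and the Schwarz inequality give, with errors in $L^1$,
\begin{align}
\Av X&=\Av\big\{-P(G')\,\Theta\pm2^{-3/2}(\nabla p)^2[Gf']\,\Theta'\big\}+o(1),\label{ibp1}\\
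\ell^{-3}\Av X^2&\le2\Big(\int|G|\Big)\Av\big\{(\nabla p)^2[|G|]\,\Theta^2\big\}+o(1).\label{ibp2}
\end{align}
For bounded $\Theta$, \eqref{odd} then yields
\begin{equation}\label{ibp}
\limsup_n\big|\big\<P(G')\,\Theta\mp2^{-3/2}(\nabla p)^2[Gf']\,\Theta'\big\>\big|\le C\sup|\Theta|\int|G| .
\end{equation}
For the rest of this section fix $f_1\in C_c^\infty(-\frac18,\frac18)$ with $\int f_1=0$ and $\int f_1^2=1$. Let $f_K=K^{1/2}f_1(K\cdot)$, $K\ge1$. By \eqref{field}, $\|U^\pm(f_K)\|_2\le C$ and $\|P(f_K'')\|_2+\|\Phi(f_K'')\|_2\le CK^2$.

\subsection{Large energies}
We prove that $p_x^2$ is uniformly integrable. Write $U^\pm=U^\pm(f_K)$ and $B=K^{7/6}$. We first bound the energy in the places where both sound fields exceed $B$. Take $F=F_0(\cdot/B)$, where $F_0$ is smooth and even, $0\le F_0\le1$, $F_0(0)=0$, and $F_0=1$ outside $(-1,1)$. Then $\<F^\pm\>\le CB^{-2}$, and $\<|nSF^\pm|\>\le CK^2B^{-2}+o(1)$ by \eqref{SU}.

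Apply Lemma \ref{inter} with $\lambda=1/K$ and $\epsilon=1/4$. The observable $d^{n/4}$ is bounded, and $|\<b^{\ell/K}F^\pm\>|\le C/B$. Also $|j^{\ell/K}|\le e^{\ell/K}+o(1)$ in $L^1$. Adding the inequalities for the two signs, we get
\begin{equation}\label{big}
\limsup_n\big\<e^{\ell/K}\,\mathbf 1\{|U^+|\ge B,\ |U^-|\ge B\}\big\>\le CK^{-1/3}.
\end{equation}

Next let $D=K^{-2}(\nabla p)^2[(f_K')^2]$, so that $D\le Ce^{\ell/K}$. Use \eqref{ibp} with $f=f_K$, $G=f_K'$ and $\Theta=\Theta_0(U^\pm)\mathbf 1\{\vartheta>M\}$, where $|\Theta_0|\le2B$ and $\Theta_0'\ge\mathbf 1_{[-B,B]}$. Since $\<\mathbf 1\{\vartheta>M\}\>\le C/M$,
\[
\limsup_nK^2\big\<D\,\mathbf 1\{\vartheta>M,\ |U^\pm|\le B\}\big\>\le CB\big(K^{1/2}+K^2M^{-1/2}\big).
\]
Together with \eqref{big}, this gives $\lim_M\limsup_n\<D\,\mathbf 1\{\vartheta>M\}\>\le CK^{-1/3}$.

Let $m=\ell/4$, and let $E_x$ be the mean of $p^2$ over $\Lambda_x$. Then $\vartheta_y\ge cE_x$ for $|y-x|\le\ell/2$. As $K$ is arbitrary, we obtain
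\[
\lim_{M\to\infty}\limsup_n\sup_{|z|\le\ell/3}\big\<(\nabla p_{x+z})^2\,\mathbf 1\{E_x>M\}\big\>=0 .
\]
For fixed $i$ we have $p_x^2\le2(\bar p_x^i)^2+C_i\sum_{0\le z<i}(\nabla p_{x+z})^2$, and $\|\bar p^i\|_2^2\le C/i$. Hence $E_x$ is uniformly integrable.

Finally, apply Lemma \ref{mov} with $g(p)=\min(p^2,M')$ and $G_x=\mathbf 1\{E_x\le M\}$. On $\{E_x\le M\}$ the Gaussian expectation in $W^g_x$ converges uniformly to $E_x$ as $M'\to\infty$. Thus $\lim_{M'}\limsup_n\<p_x^2-g(p_x)\>=0$, as required.

\subsection{The one-block estimate}
Let $\nu$ be a limit point of the law, under $\<\cdot\>$, of the configuration seen from $x$. It is translation invariant and has finite second moments. We argue along the lines of \cite{FFL}.

By \eqref{odd} and its analogue for $Y_x$, the measure $\nu$ is invariant under all exchanges and rotations. These generate all the rotations of a block that preserve its total momentum. So, given $r$, the momenta are a mixture of i.i.d.\ Gaussian sequences. By Proposition \ref{var} the means of these sequences vanish. Let $T$ and $T'$ be the spatial means of $p^2$ and $r^2$. Given $r$ and $T$, the momenta are then i.i.d.\ centered Gaussians of variance $T$.

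For smooth local $Z$ of compact support we have $\<LZ\>\to0$ and $\int SZ\,d\nu=0$, so $\int AZ\,d\nu=0$. Apply this to $\theta(p_0)\theta(r_x)$, with $\theta$ bounded, multiplied by a compactly supported function of the means of $p^2$ and $r^2$ over $[-i,i]$. The images under $A$ of these two means tend to $0$ in $L^1(\nu)$ as $i\to\infty$. Letting $\theta$ approach the identity, we find
\[
\nu\big[(r_0-r_{-1})r_x+p_0(p_{x+1}-p_x)\,\big|\,T,T'\big]=0 .
\]
Thus $C_x=\nu[r_0r_x|T,T']$ satisfies $C_0=T+C_1$ and $C_1=C_2=\cdots$. Proposition \ref{var} forces $C_1=0$, so $T'=T$.

Now take $\mathsf K=1$ in \eqref{vir}. Up to shifts of the index, $r\nabla\Phi$ is a sum of four odd observables of $L^2$ norm $O(\ell)$. By \eqref{odd}, $\<r^2\>-\<p^2\>\to0$. Therefore $\<r^2\>\to\int p_0^2\,d\nu=\int r_0^2\,d\nu$, and $r^2$ is uniformly integrable. This proves Theorem \ref{rep} i).

It also follows that the mean of $g$ over a block of size $i$ is close in $L^1$ to $\tilde g$ evaluated at the mean of $p^2$ over that block, as $n\to\infty$ and then $i\to\infty$. Moving $i$ momenta over a distance $O(\ell)$ takes $O(i\ell)$ exchanges. By \eqref{odd}, this changes the expectation of a bounded function by $O(i\ell^{-1/2})$. So the momenta in two disjoint blocks at distance $O(\ell)$ have asymptotically the same joint law as in two adjacent blocks, uniformly in the distance. This proves Theorem \ref{rep} ii).

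\subsection{The two-blocks estimate}
We first show that for smooth $\Theta$, bounded with bounded derivatives,
\begin{equation}\label{cross}
\big\<U^-(g')\,\Theta(U^+(f),\vartheta,e^{\epsilon n})\big\>\to0 .
\end{equation}
Let $Z=\Theta_0(U^-(g))\,\Theta$, with $\Theta_0$ smooth and bounded. Then $\<\ell(L+\partial_y)Z\>\to0$. By \eqref{AU}, the operator $\ell(L+\partial_y)$ sends $U^+(f)$ to $o(1)$ and $U^-(g)$ to $-2U^-(g')+o(1)$. It sends $e^{\epsilon n}$ to $o(1)$. It sends $\vartheta$ to $(j+b-e)[\rho']+o(1)$, which vanishes in $L^1$ by Theorem \ref{rep} ii). The second order terms have mean at most $C/\ell+C\<p_x^4\>/n$. This tends to zero, because $p_x^2$ is uniformly integrable and at most $Cn$. Letting $\Theta_0'$ increase to $1$ gives \eqref{cross}.

Now let $U=U^+(f_K)$, let $w=w(\vartheta,e^{\epsilon n})$ be smooth with compact support, and put
\[
\Theta=w\int_0^1e^{-(1-z^2)\vartheta/2}\sin(zU)\,dz,\qquad\text{so that}\quad\vartheta\,\Theta'-U\Theta=w\,(\cos U-e^{-\vartheta/2}).
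\]
Use \eqref{ibp} with $G'=f=f_K$, for which $\int|G|\le CK^{-3/2}$. With \eqref{cross} and Theorem \ref{rep} ii) we get
\[
\limsup_n\big|\<w\,(\cos U-e^{-\vartheta/2})\>\big|\le C\sup|w|\,K^{-3/2}.
\]
The variables $\vartheta-e^{\epsilon n}$ are uniformly integrable, uniformly in $\epsilon$. By truncation, the left side with $w=\vartheta-e^{\epsilon n}$ tends to zero as $K\to\infty$, uniformly in $\epsilon$.

For fixed $K$, apply Lemma \ref{inter} with $F=\cos$ and $\lambda=1$. The averages of $j$ and $b$ vanish in $L^1$. By \eqref{SU}, $nS\cos U$ is uniformly integrable, while $\mathfrak m$ is bounded and $\<\mathfrak m\>\le C\epsilon$. So $\lim_\epsilon\limsup_n|\<(\vartheta-e^{\epsilon n})\cos U\>|=0$. We conclude that
\[
\lim_{\epsilon\to0}\limsup_n\big|\<(\vartheta-e^{\epsilon n})\,H'(\vartheta)\>\big|=0,\qquad H(z)=\exp(-z/2).
\]
By Jensen's inequality, $\<H(e^{\epsilon n})\>\le\<H(\vartheta)\>+o(1)$. Hence the nonnegative quantity $H(e^{\epsilon n})-H(\vartheta)-H'(\vartheta)(e^{\epsilon n}-\vartheta)$ has vanishing mean in the same limit. Strict convexity and uniform integrability give Theorem \ref{rep} iii).

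\section{The Boltzmann--Gibbs principle}\label{s6}

\begin{lemma}\label{BGl}
Let $\Theta$ be Lipschitz, and suppose that $\Theta(U^\pm(f))^2$ is uniformly integrable. Then for every bounded deterministic $\varphi(t,y/n)$,
\[
\bb E\big|\mc I\big(\varphi\,\{\Phi(g)-\gamma(\vartheta)P(g)\}\,\Theta(U^\pm(f))\big)\big|\to0 .
\]
\end{lemma}

\begin{proof}
Let $m=\ell/K$. By \eqref{field}, replacing $\Phi_x$ and $p_x$ by their block means changes the fields by $O(1/K)$ in $L^2$. Thus, by \eqref{Phibar},
\[
\Phi_y(g)-\gamma(\vartheta_y)P_y(g)=\ell^{-1/2}\sum_xg\big(\tfrac{x-y}\ell\big)\big\{(\Gamma_x-\gamma(\vartheta_y))\bar p_x+W^\psi_x\big\}+O(1/K)+o(1)
\]
in $L^2$. For fixed $K$, the part containing $\Gamma_x$ is bounded in $L^2$, and it vanishes in $L^1$ by Theorem \ref{rep} ii). So its product with $\Theta$ vanishes in $L^1$.

The other part contributes $\mc I(W^\psi G)$, where
\[
G_x=\ell^{-1/2}\int\varphi\,g\big(\tfrac{x-y}\ell\big)\,\Theta(U_y^\pm(f))\,dy,\qquad\|G\|_2\le C\ell^{1/2}.
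\]
Let $\tilde G_x$ be obtained from $G_x$ by replacing each momentum in $\Lambda_x$ by $\bar p_x$. This changes $U_y^\pm(f)$ by the field of a function whose support has length $1/K$ and whose variation is $O(1/K)$. By \eqref{field}, $\|G-\tilde G\|_2\le C\ell^{1/2}K^{-3/2}$. By Proposition \ref{var}, $\|W^\psi\|_2\le C(K/\ell)^{1/2}$. Applying Lemma \ref{mov} to $\tilde G$, we get $\limsup_n\bb E|\mc I(W^\psi G)|\le C/K$. Now let $K\to\infty$.
\end{proof}

By this lemma, part ii) of Theorem \ref{BG} follows from part i). To prove i) we show that no mass is lost in the limit in \eqref{sharp}.

Pass to a subsequence along which the joint law of $\vartheta$ and the fields $P(f),R(f)$ under $\<\cdot\>$ converges. By \eqref{field}, this can be done for all piecewise smooth $f$ at once. Write $\mathbf E$ for the limiting expectation and $\gamma=\gamma(\vartheta)$. The limit law is invariant under translations of the test functions, with $\vartheta$ held fixed.

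Let $F$ be smooth with compact support. Then $\<nLF(U^\pm(f))\>\to0$, and $\<nAF(U^\pm(f))\>\to0$ by \eqref{AU}. From \eqref{SU}, Theorem \ref{rep} and Lemma \ref{BGl},
\[
\mathbf E\Big[\gamma\Big\{\mp2^{-1/2}P(f'')\,F'(U^\pm(f))+\tfrac12\vartheta\,F''(U^\pm(f))\int(f')^2\Big\}\Big]=0 .
\]
By dominated convergence this extends to $F(z)=z^2/2$. Adding the two signs and using translation invariance, $\mathbf E[\gamma P(f')^2]=\mathbf E[\gamma\vartheta]\int(f')^2$. This determines the spectral measure of $P$, with weight $\gamma$, away from the origin. So for some $\beta\ge0$,
\begin{equation}\label{white}
\mathbf E[\gamma P(f)^2]=\mathbf E[\gamma\vartheta]\int f^2+\beta\Big(\int f\Big)^2 .
\end{equation}
By \eqref{field}, this holds also for $\iota=K\mathbf 1_{[0,1/K]}$, whose field is $\ell^{1/2}\bar p$ with $m=\ell/K$. Since $\<s\>\to2\mathbf E[\gamma\vartheta]$, inequality \eqref{sharp} reads
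\[
\limsup_n\<\Gamma P(\iota)^2\>\le\mathbf E[\gamma P(\iota)^2]-\beta+CK^{-1/2}.
\]
Here $\Gamma-\gamma(\vartheta)\to0$ in measure, and $\Gamma\ge\gamma_0$. Introduce the seminorm
\[
\delta(X)=\lim_{M\to\infty}\limsup_n\|(|X|-M)_+\|_2,
\]
which vanishes exactly when $X^2$ is uniformly integrable. The last inequality implies $\beta+\gamma_0\,\delta(P(\iota))^2\le CK^{-1/2}$. For smooth $g$, $P(g)$ differs by $O(1/K)$ in $L^2$ from $P(g*\iota)$, which is an integral of translates of $P(\iota)$ against $g$. Letting $K\to\infty$, we get $\beta=0$ and $\delta(P(g))=0$.

For $R$, identity \eqref{vir} gives $\lim_n\|R(g)\|_2^2=\lim_n\|P(g)\|_2^2=\mathbf E[P(g)^2]$. If $\int g=0$, then \eqref{cross} gives $\mathbf E[U^+(g)U^-(g)]=0$, that is, $\mathbf E[R(g)^2]=\mathbf E[P(g)^2]$. Hence $\delta(R(g))=0$ in this case. For general $g$, put $g_\lambda=\lambda^{-1}g(\cdot/\lambda)$. By \eqref{white},
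\[
\lim_n\|R(g_\lambda)\|_2^2=\lim_n\|P(g_\lambda)\|_2^2\le C/\lambda .
\]
As $g-g_\lambda$ has mean zero, $\delta(R(g))=0$. Every subsequence has a further one to which this argument applies, so Theorem \ref{BG} is proved.

\section{The energy estimate}\label{s7}

We prove Theorem \ref{EE}. Let $T,N_\pm$ be a limit point as in Section \ref{s3}, and write $\gamma=\gamma(T)$. By \eqref{Nexp}, $N_\pm>0$ and $\int N_\pm\,du\le C$. Define the Fisher information
\[
I_t=\sum_\pm\iint k^2\xi_\pm^2\,du\,dk,\qquad\xi_\pm=\frac{|N_\pm-T|}{\sqrt{N_\pm T}} .
\]

\begin{lemma}
$\bb E\int_0^{t_0}I_t\,dt<\infty$.
\end{lemma}

\begin{proof}
Let $a(t,u,k)=\sum_i\varphi_i(t,u)\hat f_i(k)$ be a finite sum, with smooth $\varphi_i$ and even $f_i$. Let $\chi$ be continuous with compact support, and let $G\in C_c^\infty(-1,1)$ be an even probability density. Formulas \eqref{ibp1} and \eqref{ibp2} apply to
\[
\Theta_y=\pm\sqrt2\,\chi(\vartheta_y)\sum_i\varphi_i(t,y/n)\,U^\pm_y(f_i').
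\]
On the support of $\chi(\vartheta)$ the observable $(\nabla p)^2[G]$ is bounded, so both right sides are uniformly integrable. Their limits follow from Theorem \ref{rep} ii), the definition of $N_\pm$, and the relation $U^\pm(f)U^\mp(g')\simeq0$. Passing to the limit in \eqref{odd1}, we obtain
\[
\bb E\max_{a,\chi,G}\iiint k^2\big\{\chi(T)\,\hat G\,a\,(N_\pm-T)-C\chi(T)^2a^2N_\pm T\big\}\,dk\,du\,dt\le C
\]
for every finite family of triples $(a,\chi,G)$, with $C$ independent of the family. By monotone convergence the same holds for a countable dense family. Let $G$ approach a Dirac mass, optimize over $a$, and let $\chi$ increase to $1$.
\end{proof}

In the rest of the article, $L^q$ and $H^s$ refer to the variable $u\in\bb T$.

\begin{lemma}\label{reg}
If $I_t<\infty$, then $T_t$ is bounded and $\mc E_\infty(T_t,T_t)\le C\|T_t\|_{L^\infty}^2I_t$.
\end{lemma}

\begin{proof}
We use the sign $+$ only. For every $k$ we have $T\le N(1+\xi+\xi^2)$. Choose $k_i\in[2^i,2^{i+1}]$ with $\|\xi(\cdot,k_i)\|_{L^2}^2\le2^{-3i}I_t$. By \eqref{Nexp}, $N(\cdot,k_{i+1})$ is an average of $T$ against a probability kernel bounded by $C4^i$. So $M_i=\sup_uN(u,k_i)$ is finite, and
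\[
M_{i+1}\le M_i\big(1+C\sqrt{2^{-i}I_t}+C2^{-i}I_t\big).
\]
Hence $\sup_iM_i<\infty$. Since $N(\cdot,k)\to T_t$ in $L^1$ as $k\to\infty$, the function $T_t$ is bounded.

In the coordinate $\tau$, with dual variable $\sigma$, the map $T\mapsto N_\pm-T$ has symbol $\mp i\sigma/(k^2\pm i\sigma)$. The stated inequality now follows from $N\le\|T_t\|_{L^\infty}$ and
\begin{equation}\label{sym}
\frac1{2\pi}\int\frac{k^2\sigma^2}{k^4+\sigma^2}\,dk=2^{-3/2}|\sigma|^{3/2}.\qedhere
\end{equation}
\end{proof}

It remains to bound $T$ uniformly in time. We do this by comparing with the equation of constant viscosity $\gamma_\infty$. Given $\varphi$, let $\varphi_\pm(u,k)$ be the periodic solution of $\mp\partial_u\varphi_\pm=\gamma_\infty k^2(\varphi-\varphi_\pm)$. Testing \eqref{kin} against $\varphi_\pm$ gives
\[
\int\varphi\,\gamma k^2(N_\pm-T)\,du=\int k^2(\varphi-\varphi_\pm)\big\{(\gamma-\gamma_\infty)(N_\pm-T)-\gamma_\infty T\big\}\,du .
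\]
Define
\[
\mc R_t(\varphi)=\frac1{4\pi}\sum_\pm\iint k^2(\varphi-\varphi_\pm)(\gamma-\gamma_\infty)(N_\pm-T)\,du\,dk .
\]
Since $|\gamma-\gamma_\infty|\le C/T$, the product of the last two factors is bounded by $C\xi_\pm$ where $N_\pm\le2T$, and by $C\xi_\pm^2$ elsewhere. Using \eqref{sym}, we can therefore write $\mc R_t=\mc R_t^1+\mc R_t^2$ with
\begin{equation}\label{Rb}
|\mc R^1_t(\varphi)|\le C\sqrt{I_t\,\mc E_\infty(\varphi,\varphi)},\qquad\mc R^2_t\in L^1(\bb T),\quad\|\mc R_t^2\|_{L^1}\le CI_t .
\end{equation}
Thus \eqref{lim} says that almost surely, for all smooth $\varphi$ and almost every $t$,
\begin{equation}\label{semi}
\int(T_t-T_0)\varphi\,du=\int_0^t\big\{\mc R_s(\varphi)-\mc E_\infty(T_s,\varphi)\big\}ds .
\end{equation}
Moreover, by Lemma \ref{reg} and \eqref{sym}, whenever $I_s<\infty$ we have
\begin{equation}\label{ident}
\mc E_\infty(T_s,\varphi)-\mc R_s(\varphi)=\mc E_{T_s}(T_s,\varphi)\qquad\text{for all }\varphi\in H^{3/4}.
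\end{equation}

Let $\theta(z)=\min\{1,(z-\max T_0)_+\}$ and $H(z)=\int_0^z\theta$. Put $T^\epsilon=\rho_\epsilon*T$. By \eqref{semi} and the chain rule,
\[
\int H(T_t^\epsilon)\,du+\int_0^t\mc E_\infty\big(T_s^\epsilon,\theta(T_s^\epsilon)\big)ds=\int_0^t\mc R_s\big(\rho_\epsilon*\theta(T_s^\epsilon)\big)ds .
\]
We have $\mc E_\infty(T^\epsilon,\theta(T^\epsilon))\ge\mc E_\infty(\theta(T^\epsilon),\theta(T^\epsilon))$. So by \eqref{Rb}, $\theta(T^\epsilon)$ is bounded in $L^2H^{3/4}$. It converges to $\theta(T)$ weakly in that space, and also boundedly in measure. Hence the right side converges. By Fatou's lemma on the left side and \eqref{ident},
\[
\int H(T_t)\,du+\int_0^t\mc E_{T_s}\big(T_s,\theta(T_s)\big)ds\le0 .
\]
Both terms are nonnegative, so $T\le\max T_0$. Lemma \ref{reg} now gives $T\in L^2H^{3/4}$. By \eqref{semi} and \eqref{ident}, $T$ is an energy solution.

\section{Uniqueness results for the hydrodynamic equation}\label{s8}

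We prove Theorem \ref{t1}. Define
\[
\mc Sw(u)=\Big(\int_{\bb R}\frac{(w(v)-w(u))^2}{|v-u|^{5/2}}\,dv\Big)^{1/2},\qquad[w]=\|\mc Sw\|_{L^2}.
\]
An energy solution satisfies $\partial_tT\in L^2H^{-3/4}$. So it is continuous in time with values in $L^2$, and the equation can be tested against $L^2H^{3/4}$. Testing against $(T-\max T_0)_+$ and $(\min T_0-T)_+$ gives the stated bounds.

\subsection{Stability}
Let $T,\tilde T$ be energy solutions with the same mean, and let $w=T-\tilde T$. Since $\gamma$ is Lipschitz,
\[
|h_T(u,v)-h_{\tilde T}(u,v)|\le C\big(\mc Mw(u)+\mc Mw(v)\big)|u-v|^{-5/2},
\]
where $\mc M$ is the Hardy--Littlewood maximal operator. Testing the difference of the two equations against $w$ gives
\begin{equation}\label{stab}
\frac d{dt}\|w\|_{L^2}^2+c[w]^2\le C\,\|\mc Mw\cdot\mc S\tilde T\|_{L^2}^2 .
\end{equation}
As $w$ has mean zero, $\|w\|_{L^\infty}\le C\|w\|_{L^2}^{1/3}[w]^{2/3}$. By Young's inequality,
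\begin{equation}\label{stab2}
\frac d{dt}\|w\|_{L^2}^2+c[w]^2\le C[\tilde T]^6\|w\|_{L^2}^2 .
\end{equation}
So a solution that is bounded in $H^1$ is unique among all energy solutions. It remains to construct one.

\subsection{Existence of a regular solution}
The Fourier--Galerkin approximations of \eqref{hydro} are translation invariant and satisfy \eqref{stab2}. Apply this inequality to an approximation and a translate of it, and pass to the limit in the difference quotient. With $T'=\partial_uT$,
\[
\frac d{dt}\|T'\|_{L^2}^2+c[T']^2\le C\|T'\|_{L^2}^8 .
\]
By the Aubin--Lions lemma, a subsequence converges uniformly to a solution in $L^\infty H^1\cap L^2H^{7/4}$, on a time interval that depends only on $\|T_0'\|_{L^2}$. Suppose that the maximal existence time $t_1$ is finite. We obtain a contradiction by bounding $\|T'\|_{L^2}$ on $[t_1/2,t_1)$.

We use the following result of Felsinger and Kassmann \cite{FeK}. Consider a linear equation $\partial_tw(u)=\mathrm{p.v.}\int h_t(u,v)(w(v)-w(u))\,dv$, where $h_t$ is measurable, symmetric and comparable to $|u-v|^{-5/2}$. Then bounded weak solutions are H\"older continuous in the interior, with bounds that depend only on $\sup|w|$, the comparability constants and the distance to the boundary. Our $T$ solves such an equation. It can be continued past $t_1$ as a bounded solution of one, by choosing any admissible kernel for later times. So $\|T_t\|_{C^\alpha}\le C$ on $[t_1/2,t_1)$ for some $\alpha>0$.

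Apply \eqref{stab} to difference quotients of $T$. By H\"older's inequality and the maximal inequality,
\begin{equation}\label{H1}
\frac d{dt}\|T'\|_{L^2}^2+cX^2\le C\|T'\|_{L^{7/2}}^2\|\mc ST\|_{L^{14/3}}^2,\qquad X=[T'].
\end{equation}
The Littlewood--Paley blocks $T^{(i)}$ of $T-\int T$ satisfy $\|T^{(i)}\|_{L^\infty}\le C2^{-\alpha i}$ and $\|T^{(i)}\|_{L^2}\le C2^{-7i/4}X$. The inequalities of Minkowski and Bernstein give $\|\mc ST^{(i)}\|_{L^q}\le C2^{3i/4}\|T^{(i)}\|_{L^q}$ for $q\ge2$. We use the $L^\infty$ bound for $i\le i_0$ and interpolate for $i>i_0$. This gives
\[
\|T'\|_{L^{7/2}}\le C(i_0)+C2^{-3\alpha i_0/7}X^{4/7},\qquad\|\mc ST\|_{L^{14/3}}\le C(i_0)+C2^{-4\alpha i_0/7}X^{3/7}.
\]
For large $i_0$, the right side of \eqref{H1} is at most $\frac c2X^2+C$. Hence $\|T'\|_{L^2}$ stays bounded up to time $t_1$, and the solution is global. It is continuous, because it is bounded in $H^1$ and continuous in time with values in $L^2$. This proves Theorem \ref{t1}.

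\end{document}
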